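\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}

\title[Secondary propagation and non-integrable systems]{Secondary propagation of analytic microsupport and non-integrable systems}
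\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a secondary propagation theorem for eigenfunctions, and exponentially accurate quasimodes, of self-adjoint semiclassical differential operators with real-analytic coefficients. If the analytic microsupport carries an ergodic measure with a positive Lyapunov exponent, then it contains a complete line in the fastest stable or unstable manifold of almost every point. If the largest exponent is simple, it contains the whole of one of these manifolds. The dimension is arbitrary, and we assume neither integrability, nor uniform hyperbolicity, nor any pinching or pressure condition.

As an application, we show that on an orientable analytic surface with topologically transitive geodesic flow, the microsupport of any sequence of eigenfunctions either is the entire cosphere bundle or has zero topological entropy. In mixed phase space we obtain ``all or nothing'' laws for homoclinic classes and for the transition chains of Arnold diffusion.
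\end{abstract}

\maketitle

\section{Introduction}

\subsection{Secondary propagation}
The part of phase space occupied by a sequence of eigenfunctions is closed and invariant under the Hamilton flow. Most flows have a great many closed invariant sets, and one would like to know which of them can occur. For completely integrable systems, Vasy and Wunsch \cite{VW} discovered a further constraint: over a Liouville torus the second microlocal wavefront set is invariant under a second flow, whose direction is the one in which the linearized dynamics grows. This mechanism, developed in \cite{Wunsch,AM,AFM}, prevents quasimodes from concentrating on a single closed orbit of a nondegenerate resonant torus.

A typical perturbation destroys the resonant tori. In their place appear hyperbolic orbits, homoclinic tangles and chaotic zones, interspersed with elliptic islands, and the growth of the linearized flow becomes exponential and non-uniform. The purpose of this paper is to show that there is a secondary propagation law in this setting as well, and that it holds for every analytic Hamiltonian.

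The law concerns the \emph{analytic microsupport} $\MS(u)$, the set of points of phase space near which a family $u=u_h$ fails to be $O(e^{-\delta/h})$ for any $\delta>0$. Let $\mu$ be an ergodic measure on $\MS(u)$ whose largest Lyapunov exponent is positive.\footnote{The measure $\mu$ need not be a semiclassical measure of $u$, or a component of one. It may, for instance, be the measure on any hyperbolic closed orbit in $\MS(u)$.} Through almost every point $z$ pass a fastest unstable manifold $W^+(z)$ and a fastest stable manifold $W^-(z)$, each of which has a natural linear structure. Our main result, Theorem~\ref{thm:main}, says that \emph{$\MS(u)$ contains all of $W^+(z)$, or all of $W^-(z)$, or a complete line in each of them.} All three cases occur. The corresponding statement for the $C^\infty$ wavefront set is false (Remarks~\ref{rem:sol} and~\ref{rem:smooth}).

The closest earlier results are for uniformly hyperbolic systems. Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN} proved, using the fractal uncertainty principle \cite{BD}, that semiclassical measures on Anosov surfaces have full support. In higher dimensions, the support is known to contain a fast stable or unstable line in several algebraic models: for cat maps with a simple dominant eigenvalue (Dyatlov--J\'ez\'equel \cite{DJez}), for complex hyperbolic quotients (Athreya--Dyatlov--Miller \cite{ADM}), and for real hyperbolic manifolds (Kim--Miller \cite{KM}, using \cite{Cohen}). Where they apply, these results are much stronger than ours, since they concern mass of size one. We take from them the idea of playing holes in the fast unstable direction against holes in the fast stable direction. We also mention the theorem of Bony--Fujii\'e--Ramond--Zerzeri \cite{BFRZ} on propagation through a hyperbolic fixed point, in which the solution is assumed small on the whole punctured incoming manifold.

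The fractal uncertainty principle requires holes at every location and every scale, and it is in producing them that uniform hyperbolicity is used. We work instead along a single typical orbit, where Poincar\'e recurrence supplies holes at a positive proportion of scales around one point. We blow up at that point and test $u$ against strongly squeezed Gaussians. Each hole in the stable direction then allows us to enlarge a given hole in the unstable direction by a fixed factor in volume, and we repeat this until the hole swallows the point. The enlargement step adapts Sj\"ostrand's proof \cite{Sj} of Kashiwara's ``watermelon'' theorem. When the largest exponent is simple, its iteration is a form of Beurling's gap theorem (see \cite{Koosis}).

\subsection{An application to eigenfunctions of non-integrable Hamiltonians}
According to Percival's picture \cite{Percival}, an eigenfunction of a system with mixed phase space should either be attached to regular motion or be spread over a chaotic region. The results on the chaotic side, such as \cite{Riviere,Galkowski}, are statistical: they allow exceptional subsequences. In \S\ref{sec:consequences} we deduce from Theorem~\ref{thm:main} statements that hold, at the exponential scale, for \emph{every} sequence of eigenfunctions.

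On a surface, if $\MS(u)$ carries one hyperbolic measure or closed geodesic, then it carries all those homoclinically related to it. If the surface is orientable and its geodesic flow is topologically transitive, then \emph{either $\MS(u)$ is the entire cosphere bundle or the flow on it has zero topological entropy} (Theorem~\ref{thm:transitive}). For sequences whose semiclassical measure has positive entropy, this improves the general lower bound $e^{-C/h}$ for the mass in an open set to $e^{-o(1)/h}$, and the bound $O(1/h)$ of Donnelly--Fefferman \cite{DF} for the order of vanishing to $o(1/h)$.

In higher dimensions, we show that $\MS(u)$ contains all or none of the whiskered tori of a transition chain, so that Arnold diffusion is visible in each stationary state that touches the chain. We also show that a horseshoe cannot trap waves exponentially well. For the much stronger, polynomial, bounds that are available under a pressure condition or in dimension two, see \cite{NZ,Vacossin}.

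Our method gives no information about measures all of whose exponents vanish. In particular we do not address the question on Liouville tori left open in the erratum to \cite{VW}.

\section{The Depth Function}\label{sec:depth}

Let $X$ be a compact real-analytic manifold of dimension $n$ without boundary. Let $P$ be a formally self-adjoint operator on half-densities, given in analytic coordinates by a finite sum $\sum h^j p_{j\alpha}(y)(hD_y)^\alpha$ with real-analytic coefficients. We assume that the Hamilton flow $\varphi_t$ of its principal symbol is complete. Throughout, $h$ runs through a sequence tending to $0$, and $u=u_h$ satisfies
\begin{equation}\label{quasimode}
\norm{u}\leq 1,\qquad \norm{(P-E_h)u}=O(e^{-c/h})
\end{equation}
for some $c>0$ and real numbers $E_h$. Norms of functions are taken in $L^2$.

We begin on $\RR^n$. For $w\in\RR^{2n}$ and $S\in \mathrm{Sp}(2n,\RR)$, let $g_{w,S}$ be obtained from $(\pi h)^{-n/4}e^{-|y|^2/2h}$ by applying a metaplectic operator quantizing $S$ and then the phase space translation by $w$. We call $S$ a \emph{frame}. We recall (see \cite{Folland}) that
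\begin{equation}\label{resolution}
f=(2\pi h)^{-n}\int\ang{f,g_{w,S}}\,g_{w,S}\,dw,
\end{equation}
and that, for a constant $c(S,S')\in(0,1]$,
\begin{equation}\label{overlap}
\begin{gathered}
|\ang{g_{w,S},g_{w',S'}}|=c(S,S')\,e^{-q_{S,S'}(w-w')/h},\\
q_{S,S'}(v)=\tfrac12\ang{(SS^t+S'S'^t)^{-1}v,v}.
\end{gathered}
\end{equation}

\begin{definition}
The \emph{depth} of a bounded family $f=f_h\in L^2(\RR^n)$ at $w$, in the frame $S$, is
$$
D_f(w,S)=\liminf_{h\to0,\ w'\to w}\big(-h\log|\ang{f,g_{w',S}}|\big)\in[0,\infty].
$$
\end{definition}

To transfer this to $X$, fix a compact set $\cK\subset T^*X$, a finite analytic atlas whose charts extend to slightly larger ones, and a small $\rho>0$. To each $z$ in a compact neighborhood of $\cK$ assign, measurably, a chart containing the ball of radius $4\rho$ about the base point of $z$. Let $(y_z,\zeta_z)$ be the canonical coordinates of $z$ in this chart, and write $z+w$ for the point with coordinates $(y_z,\zeta_z)+w$. Take a real $\chi\in C_c^\infty(\{|y|<2\rho\})$ equal to $1$ for $|y|\leq\rho$, and set
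$$
u_z(y)=\chi(y)e^{-iy\cdot\zeta_z/h}u(y_z+y),\qquad D_z=D_{u_z}.
$$
The analytic microsupport $\MS(u)$ is the closed set characterized by
$$
z+w\in\MS(u)\iff D_z(w,I)=0\qquad(|w|\leq\rho/2).
$$
It is independent of all choices, and under \eqref{quasimode} it is invariant under $\varphi_t$; see \cite{Sj,Martinez}. We will use the following properties of the depth.

\renewcommand{\theenumi}{\roman{enumi}}
\begin{enumerate}
\item\label{p:lsc}
$D_f(\cdot,S)$ is lower semicontinuous. If it is at least $b$ on a compact set, and $b'<b$, then $|\ang{f,g_{w,S}}|\leq e^{-b'/h}$ on a neighborhood of that set for all small $h$.

\item\label{p:psh}
The function $w\mapsto |w|^2/4-D_f(Sw,S)$ is plurisubharmonic, or identically $-\infty$, in the variable $y-i\zeta$, where $w=(y,\zeta)$.

\item\label{p:frame}
For any two frames,
$$
D_f(w,S)\geq\inf_{w'}\big\{D_f(w',S')+q_{S,S'}(w-w')\big\}.
$$
In particular, whether $D_f(w,S)$ vanishes does not depend on $S$. If $S=Z(S_1\oplus I)$ and $S'=Z(S_1'\oplus I)$, with $Z$ symplectic and $S_1,S_1'$ acting on the first $k$ pairs of conjugate variables, the infimum may be restricted to $w'\in w+Z(\RR^{2k}\oplus0)$.

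\item\label{p:uniform}
For each $\theta>0$ there is $\theta'>0$ such that $D_z(w,I)\geq\theta'$ whenever $z\in\cK$, $|w|\leq\rho/2$ and $\dist(z+w,\MS(u))\geq\theta$.
\end{enumerate}

Property \eqref{p:lsc} is immediate from the definition. For \eqref{p:psh}, note that $|\ang{f,g_{Sw,S}}|$ is $e^{-|w|^2/4h}$ times the modulus of an entire function, the Bargmann transform. The function in question is therefore the decreasing limit, as $h_0\to0$, of the regularized suprema over $h\leq h_0$ of a family of plurisubharmonic functions that is locally bounded above. For \eqref{p:frame}, expand $g_{w,S}$ by \eqref{resolution} in the frame $S'$ and use \eqref{overlap}. Outside a large ball we use the Gaussian decay, and inside it we apply \eqref{p:lsc} on a finite cover by small balls. For the last assertion, use \eqref{resolution} in the first $k$ variables only. Finally, within one chart $\min(D_z(w,I),\rho^2/8)$ is a lower semicontinuous function of the point $z+w$ alone, and \eqref{p:uniform} follows by compactness.

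\section{The Model Case: Enlarging a Hole}\label{sec:model}

No equation is involved in this section. Split
$$
\RR^{2n}=\RR^k_x\oplus\RR^k_\xi\oplus\RR^{2(n-k)},
$$
with $\xi$ conjugate to $x$. Fix $f$ and a symplectic matrix $Z$, and for $G\in \mathrm{GL}(k,\RR)$ put
\begin{equation}\label{fastdepth}
D(x,\xi;G)=D_f\big(Z(x,\xi,0),\,Z(G\oplus G^{-t}\oplus I)\big).
\end{equation}
This depends on $G$ only through $\Sigma=GG^t$. By \eqref{p:frame}, with $\Sigma'=G'G'^t$,
\begin{multline}\label{change}
D(x,\xi;G)\geq\inf_{x',\xi'}\Big\{D(x',\xi';G')
+\tfrac12\ang{(\Sigma+\Sigma')^{-1}(x-x'),x-x'}\\
+\tfrac12\ang{(\Sigma^{-1}+\Sigma'^{-1})^{-1}(\xi-\xi'),\xi-\xi'}\Big\}.
\end{multline}

Fix a center $x_0\in\RR^k$ and let $B$ be the closed unit ball of $\RR^k$. We consider holes that are ellipsoids $x_0+GB$ in the $x$ variables. To examine such a hole at the scale of symplectic area $a>0$, set
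$$
d_{G,a}(x,\xi)=a^{-1}D\big(x_0+Gx,\ aG^{-t}\xi;\ a^{-1/2}G\big).
$$
By \eqref{p:psh}, for each unit vector $\nu\in\RR^k$,
\begin{equation}\label{super}
(t,s)\mapsto d_{G,a}(x+t\nu,\xi+s\nu)-t^2/2\quad\text{is superharmonic on }\RR^2
\end{equation}
(or identically $+\infty$). Given $\eta>0$, we call $(G,a)$ \emph{admissible} if
$$
d_{G,a}(x,\xi)\geq\eta\quad\text{for }|x|\leq1,\ |\xi|\leq\eta.
$$
Admissibility is unchanged when $G$ is multiplied on the right by an orthogonal matrix. Let $R=\sqrt{8k}$.

\begin{lemma}\label{lem:growth}
For each $\vartheta\in(0,1)$ there exist $\eta\in(0,1/4]$, $\kappa\in(0,1)$ and a matrix
$$
M=\diag\big(1+\gamma,\,1-\tfrac{\gamma}{2k},\dots,1-\tfrac{\gamma}{2k}\big),\qquad 0<\gamma<1,\quad\det M>1,
$$
depending only on $k$ and $\vartheta$, with the following property. Let $(G,a)$ be admissible and $0<a'\leq\kappa a$. Suppose that for each unit vector $\nu$ with $|\nu_1|\geq1/R$ there is $s_0\in[-R,R]$ such that
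\begin{equation}\label{xihole}
d_{G,a'}(x,\xi)\geq\vartheta\quad\text{for }|x|\leq2,\ |\xi-s_0\nu|\leq\vartheta.
\end{equation}
Then $(GM,a')$ is admissible.
\end{lemma}

\begin{proof}
Write $d=d_{G,a'}$. We first claim that if $\kappa$ is small in terms of $\eta$ and $k$, then
\begin{equation}\label{wall}
d(x,\xi)\geq\tfrac12(1-|x|)^2-\kappa\quad\text{for }|x|\leq1,\ |\xi|\leq R+2.
\end{equation}
Indeed, with $\kappa'=a'/a\leq\kappa$, inequality \eqref{change} reads
$$
d(x,\xi)\geq\inf_{x',\xi'}\Big\{\frac{d_{G,a}(x',\kappa'\xi')}{\kappa'}+\frac{|x-x'|^2+\kappa'|\xi-\xi'|^2}{2(1+\kappa')}\Big\}.
$$
If $|x'|\geq1$, the expression in braces is at least the right side of \eqref{wall}. If $\kappa'|\xi'|\geq\eta$, it is at least $\eta^2/(16\kappa')\geq1$. In the remaining case it is at least $\eta/\kappa'\geq1$.

The constant $\frac12$ in \eqref{wall} is the same as the one in \eqref{super}, and this allows us to cross the unit sphere. Let $|\nu|=1$ and $|\nu_1|\geq1/R$, and let $\xi_\perp\perp\nu$ with $|\xi_\perp|\leq\vartheta/2$. Put
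$$
\tilde d(t,s)=d\big((1+t)\nu,\,\xi_\perp+s\nu\big).
$$
The function $\tilde d-t^2/2+\kappa$ is superharmonic and nonnegative on the rectangle $-1<t<0$, $|s|<R+1$. By \eqref{xihole} it is at least $\vartheta/2$ on the smaller rectangle $-\vartheta/2\leq t\leq-\vartheta/4$, $|s-s_0|\leq\vartheta/2$. Comparing it with the harmonic measure of the smaller rectangle and using Hopf's lemma, we obtain
$$
\tilde d(t,s)\geq c_1|t|-\kappa\quad\text{for }-\tfrac12\leq t<0,\ |s|\leq\tfrac12,
$$
where $c_1>0$ depends only on $k$ and $\vartheta$. Recall also that $\tilde d\geq0$ everywhere. Let $\rho_1\leq\min(1/4,\vartheta)$, and apply the mean value inequality for \eqref{super} on discs of radius $\rho_1$. This gives
$$
\tilde d(t,s)\geq c_2\rho_1-\kappa-\rho_1^2/8\quad\text{for }|t|,|s|\leq\rho_1/2,
$$
with $c_2$ a fixed positive multiple of $c_1$. Fix such a $\rho_1$ with $\rho_1\leq2c_2$. The right side is then at least $c_2\rho_1/2$ as soon as $\kappa\leq c_2\rho_1/4$.

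Now consider the open set
$$
U=\{|x|<1\}\cup\{|x|<1+\rho_1/2,\ |x_1|>|x|/R\}.
$$
The ray in the direction $\nu$ leaves $MB$ at distance
$$
1+\gamma\Big(\nu_1^2-\frac{1-\nu_1^2}{2k}\Big)+O(\gamma^2)
$$
from the origin, and the coefficient of $\gamma$ is at most $-5/(16k)$ when $|\nu_1|\leq1/R$. Hence we may fix $\gamma$ so small that $MB\subset U$ and $\det M>1$. Fix also a compact neighborhood $U'\subset U$ of $MB$. By \eqref{wall} and the preceding paragraph, there is $\eta_1=\eta_1(k,\vartheta)>0$ such that
$$
d\geq\eta_1\quad\text{on }U'\times\{|\xi|\leq\rho_1/2\}
$$
whenever \eqref{wall} holds with $\kappa$ sufficiently small. A last application of \eqref{change} gives
$$
d_{GM,a'}(x,\xi)\geq\inf_{x',\xi'}\Big\{d(x',\xi')+\tfrac1{10}|Mx-x'|^2+\tfrac1{10}|M^{-1}\xi-\xi'|^2\Big\}.
$$
For $|x|\leq1$ and $|\xi|\leq\eta$ this is at least $\eta$, provided $\eta$ is small in terms of $\eta_1$, $\rho_1$ and $U'$. None of these depends on $\eta$ or $\kappa$, so we may now fix $\eta$ and, finally, $\kappa$.
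\end{proof}

\section{Propagation of Depth for Short Times}\label{sec:short}

Let $\tau\neq0$ be small in terms of $\cK$ and $\rho$, and set $F=\varphi_\tau$. For $z\in\cK$ define
$$
F(z+w)=Fz+F_z(w),\qquad A_z=dF_z(0).
$$
We show that a point of small depth is carried close to another point of small depth. Exponentially accurate propagation of Gaussians is classical (see for instance \cite{HJ}). What we need is that the estimate keeps its form for highly eccentric frames, within a range that depends polynomially on the eccentricity.

\begin{proposition}\label{prop:step}
There is a constant $C_0$ with the following property. Let $z\in\cK$, $L\geq2$, $\norm{S},\norm{S'}\leq L$ and $|w|\leq L^{-C_0}$. If
$$
D_z(w,S)<b\leq L^{-C_0},
$$
then there is $w'$ such that
$$
D_{Fz}(w',S')<b,\qquad |S'^{-1}(w'-F_z(w))|\leq C_0\norm{S'^{-1}A_zS}\sqrt b.
$$
\end{proposition}

\begin{proof}
Constants $C,C_1,C_2$ are independent of $z,L,S,S',w,w'$ and $h$. We call a quantity \emph{negligible} if it is $O(\exp(-L^{-C}/h))$ for some $C$, where the implied constant may depend on $L$. Powers of $h$ are then harmless. Up to normalization and phase space translation, $g_{w,S}$, $g_{w',S'}$ and their semiclassical Fourier transforms have the form $e^{iq/h}$, where $q$ is a quadratic form satisfying
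\begin{equation}\label{qbounds}
\Im q(Y)\geq L^{-C}|Y|^2,\qquad|q(Y)|\leq L^C|Y|^2\qquad(Y\text{ real}).
\end{equation}

We use the following form of non-stationary phase. Let
$$
\Psi(Y)=\psi(Y)-\ell\cdot Y+q(Y-Y_0).
$$
Here $\ell$ and $Y_0$ are real, $q$ satisfies \eqref{qbounds}, and $\psi$ is real for real $Y$ and is holomorphic and bounded on a complex ball of fixed size about $Y_0$. Suppose that $|\nabla\Psi(Y_0)|\geq L^{-C_1}$. Then the integral of $e^{i\Psi/h}$ against a bounded holomorphic amplitude, over a smaller real ball of fixed size about $Y_0$, is negligible. Indeed, with $\mathbf n=\nabla\Psi(Y_0)/|\nabla\Psi(Y_0)|$, Taylor's formula gives, for small $t\geq0$,
\begin{align*}
\Im\Psi(Y+it\mathbf n)&\geq L^{-C}|Y-Y_0|^2+t\big(L^{-C_1}-L^C|Y-Y_0|\big)-L^Ct^2\\
&\geq\tfrac12L^{-C}|Y-Y_0|^2+tL^{-C_1}-L^{4C}t^2.
\end{align*}
It therefore suffices to translate the ball by $it\mathbf n$ with $t=\frac12L^{-C_1-4C}$ and to apply Stokes' theorem.

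We work first in the chart of $z$, centered at $z$, and conjugate $P$ by $e^{iy\cdot\zeta_z/h}$. The analytic WKB construction \cite[Theorem~9.3]{Sj}, with $\zeta$ as a parameter, gives a phase $\phi(t,y,\zeta)$ and an amplitude $\mathfrak a(t,y,\zeta;h)$ such that, for real arguments,
$$
(hD_t+P)\big(\mathfrak a\,e^{i\phi/h}\big)=O(e^{-1/Ch}),\qquad\phi|_{t=0}=y\cdot\zeta,\qquad\mathfrak a|_{t=0}=1.
$$
Both are holomorphic and uniformly bounded on a complex neighborhood of the origin, and $\phi$ is the real generating function of $\varphi_t$. By compactness of $\cK$ the neighborhood may be taken independent of $z$, and we choose $\rho$, and then $\tau$, small compared with its size.

Write $w=(y_0,\zeta_0)$ and set
$$
v(t,y)=\chi(y)(2\pi h)^{-n/2}\int_{|\zeta-\zeta_0|\leq\rho}e^{i\phi(t,y,\zeta)/h}\,\mathfrak a\;\widehat{g}_{w,S}(\zeta)\,d\zeta.
$$
The gradient of the phase of this integral at $\zeta_0$ is $\partial_\zeta\phi(t,y,\zeta_0)-y_0$. Since $\partial_y\partial_\zeta\phi$ is close to the identity, the integral and its derivatives are negligible when $y$ is at a fixed positive distance from the base point of $\varphi_t(z+w)$. In particular they are negligible on $\supp d\chi$. Thus $(hD_t+P)v$ is negligible for $t$ between $0$ and $\tau$, and so is $v(0)-\chi g_{w,S}$. By \eqref{quasimode} and self-adjointness, $|\ang{u,v(t)}|$ is constant up to a negligible error.

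We now cut $v(\tau)$ off to a small fixed ball about the base point of $F(z+w)$, and express it in the centered chart of $Fz$. Calling the result $\tilde v$, we have
\begin{equation}\label{transfer}
|\ang{u_z,g_{w,S}}|=|\ang{u_{Fz},\tilde v}|+\text{negligible}.
\end{equation}
Here $\tilde v$ is given by an integral of the same form, with a phase $\phi(y,\zeta)$ that generates $F_z$. That is, $F_z(\partial_\zeta\phi,\zeta)=(y,\partial_y\phi)$.

Let $F_z(w)=(y_1,\zeta_1)$ and $w'=(y',\zeta')$, and put $\Delta=w'-F_z(w)$ and $\beta=\norm{S'^{-1}A_zS}\geq1$. We claim that for a suitable $C_1$,
\begin{equation}\label{kernel}
\ang{\tilde v,g_{w',S'}}=
\begin{cases}
O\big(h^{-C}e^{-|S'^{-1}\Delta|^2/(20\beta^2h)}\big)+\text{negligible},&|\Delta|\leq L^{-C_1},\\
\text{negligible},&|\Delta|\geq L^{-C_1}.
\end{cases}
\end{equation}
This is clear when $y'$ is at a fixed positive distance from $y_1$. Otherwise the inner product is, up to normalization, an integral in $Y=(y,\zeta)$ with phase
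$$
\Psi(Y)=\phi(y,\zeta)-y_0\cdot\zeta-\zeta'\cdot y+q(Y-Y_0),\qquad Y_0=(y',\zeta_0),
$$
where $q$ satisfies \eqref{qbounds} and the cutoffs are equal to $1$ near $Y_0$. Since $|\nabla\Psi(Y_0)|\geq|\Delta|/C$, the second case of \eqref{kernel} follows from non-stationary phase, whatever the value of $C_1$.

In the first case, let $Q$ be obtained from $\Psi$ by replacing $\phi$ with its Taylor polynomial of degree two at $Y_*=(y_1,\zeta_0)$. Its complex critical point $Y_c$ satisfies $|Y_c-Y_*|\leq L^C|\Delta|$. The integral of $e^{iQ/h}$ over $\RR^{2n}$ is, up to normalization, the inner product of $g_{F_z(w),\,dF_z(w)S}$ with $g_{w',S'}$. If $C_0$ is large then $\norm{S'^{-1}dF_z(w)S}\leq2\beta$, so \eqref{overlap} gives
$$
I_c:=\Im Q(Y_c)\geq\frac{|S'^{-1}\Delta|^2}{10\beta^2}\geq L^{-C}|\Delta|^2.
$$
Restrict the integral to the ball $|Y-Y_*|\leq L^{-C_2}$ and translate this ball by $i\Im Y_c$. If $C_1$ is large compared with $C_2$, both operations cause negligible errors. On the translated ball $Y-Y_c$ is real, and
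$$
\Im\Psi(Y)\geq I_c+L^{-C}|Y-Y_c|^2-C|Y-Y_c|^3-L^{C}|\Delta|^3\geq I_c/2,
$$
provided $C_2$ and $C_1$ are large. This proves \eqref{kernel}.

Finally, suppose that $D_{Fz}(\cdot,S')\geq b$ on the closed ellipsoid $|S'^{-1}\Delta|\leq C_0\beta\sqrt b$, and expand $\ang{u_{Fz},\tilde v}$ by \eqref{resolution} in the frame $S'$. By \eqref{p:lsc}, the ellipsoid contributes at most $e^{-(b-o(1))/h}$. Since $\tilde v$ has bounded support and $\norm{\tilde v}_{H^1}=O(h^{-C})$, the region $|w'|\geq e^{\epsilon/h}$ contributes $O(h^{-C}e^{-\epsilon/h})$, by the Cauchy--Schwarz inequality. Take $\epsilon$ to be a sufficiently large fixed power of $1/L$. Then by \eqref{kernel} the remaining region contributes $O(e^{-b/h})$ plus a negligible term, if $C_0$ is large. As $b\leq L^{-C_0}$, all negligible terms are $O(e^{-b/h})$. These estimates remain valid, with the same ellipsoid, when $w$ is replaced by any sufficiently close point. By \eqref{transfer} we get $D_z(w,S)\geq b$, contrary to the hypothesis.
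\end{proof}

\section{Propagation along the Fastest Stable and Unstable Manifolds}\label{sec:main}

Let $\mu$ be a compactly supported, ergodic, $\varphi_t$-invariant probability measure on $T^*X$, and assume that its largest Lyapunov exponent $\lambda$ is positive. We refer to \cite{BP} for Oseledets' theorem and Pesin's stable manifolds. At almost every $z$ the tangent space splits as
$$
E^+(z)\oplus E^-(z)\oplus E^0(z),
$$
where $E^\pm$ are the Oseledets spaces of $\pm\lambda$ and $E^0$ is the sum of the others. Since the flow is symplectic, $E^\pm$ are isotropic, of the same dimension $k$, and dual to each other, and $E^0$ is the symplectic complement of their sum. The \emph{fastest unstable and stable manifolds} of $z$ are
$$
W^\pm(z)=\Big\{z':\ \limsup_{t\to+\infty}\frac1t\log\dist(\varphi_{\mp t}z',\varphi_{\mp t}z)\leq-\lambda\Big\}.
$$
They carry a linear structure.\footnote{This is the simplest case of non-stationary normal forms; see \cite{KS}. We recall the construction below, as we need its stability under perturbation.} Namely, there are bijective immersions $\Phi^\pm_z:E^\pm(z)\to W^\pm(z)$, characterized by
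\begin{equation}\label{Phi}
\varphi_{\mp t}\Phi_z^\pm(v)=\varphi_{\mp t}z+d\varphi_{\mp t}v+O(e^{-5\lambda t/4}),\qquad t\to+\infty,
\end{equation}
and they satisfy $\varphi_t\circ\Phi_z^\pm=\Phi^\pm_{\varphi_tz}\circ d\varphi_t$. By a \emph{line} in $W^\pm(z)$ we mean the image of a one-dimensional subspace of $E^\pm(z)$.

\renewcommand{\theenumi}{\Roman{enumi}}
\begin{theorem}\label{thm:main}
Let $u$ satisfy \eqref{quasimode}, let $\mu$ be as above, and assume that $\supp\mu\subset\MS(u)$. Then at least one of the following holds.
\begin{enumerate}
\item $W^+(z)\subset\MS(u)$ for $\mu$-almost every $z$.
\item $W^-(z)\subset\MS(u)$ for $\mu$-almost every $z$.
\item For $\mu$-almost every $z$, $\MS(u)$ contains a line in $W^+(z)$ and a line in $W^-(z)$.
\end{enumerate}
In particular, if $\lambda$ is simple then \textup{(I)} or \textup{(II)} holds.
\end{theorem}

\begin{remark}\label{rem:sol}
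None of the alternatives can be dropped. Take a hyperbolic matrix in $\mathrm{SL}(m,\ZZ)$ with distinct positive eigenvalues $e^{\lambda_i}$. Let $X$ be its mapping torus, with the metric $dt^2+\sum e^{2\lambda_it}dx_i^2$. For $1/h\in2\pi\mathbb N$, the function $u=e^{it/h}$ satisfies $h^2\Delta u=u$, where $\Delta$ is the nonnegative Laplacian. Its microsupport is the graph of $dt$. Along the unit speed geodesics of this graph the nonzero exponents are the numbers $\pm\lambda_i$, and those tangent to the graph are the $\lambda_i$. For $m=2$ the largest exponent is double, and only (III) holds. For $m=3$ it is simple, and exactly one of (I) and (II) holds; replacing $u$ by $\bar u$ exchanges them.

Positivity of $\lambda$ is needed for any spreading at all: the highest weight spherical harmonics have a single closed orbit as their microsupport.
\end{remark}

\begin{remark}\label{rem:smooth}
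The theorem is false for the $C^\infty$ wavefront set. Consider a one-dimensional double well with a nondegenerate barrier top, in which one well has the strictly longer period at all energies slightly below the barrier. Near each such energy, the Bohr--Sommerfeld rules give eigenfunctions that are $O(h^\infty)$ in the other well. A diagonal sequence, with energies tending slowly to the barrier top, has one lobe of the separatrix as its wavefront set. This contains the hyperbolic fixed point but, locally, only half of each of $W^\pm$.
\end{remark}

We now prove the theorem. Write $K=\MS(u)$ and take $\cK=\supp\mu$. The measure $\mu$ is ergodic for $\varphi_\tau$ for all but countably many $\tau$. Choose such a $\tau>0$ so small that Proposition~\ref{prop:step} applies to $F=\varphi_\tau$ and to $F^{-1}$. Multiplying $P$ by $\tau$, we may assume that $F=\varphi_1$. The properties of $z$ in the theorem are invariant under $F$, and replacing $P$ by $-P$ exchanges $W^+$ and $W^-$. It is therefore enough to derive a contradiction from the assumption that
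\begin{equation}\label{contra}
\text{for almost every $z$, $W^+(z)\not\subset K$ and $K$ contains no line in $W^-(z)$.}
\end{equation}
We write $z_j=F^jz$, and we let $A_{j,i}=dF^{j-i}(z_i)$, expressed in the charts of $z_i$ and $z_j$.

\subsection{Orbits with errors}
For almost every $z$ there is a constant $C_1$ such that
\begin{equation}\label{block}
\norm{A_{j,i}}\leq C_1e^{\lambda(j-i)+\lambda|i|/8},\qquad
\norm{A_{j,0}|_{E^+}}\leq C_1e^{-7\lambda|j|/8}\qquad(i\leq j\leq0).
\end{equation}
Let $\sigma=3\lambda/4$, and give sequences $y=(y_j)_{j\leq0}$ in $\RR^{2n}$ the norm $\norm{y}=\sup e^{\sigma|j|}|y_j|$. For small $y$ set
$$
\cN(y)_j=\sum_{i<j}A_{j,i+1}\big(F_{z_i}(y_i)-A_{i+1,i}\,y_i\big).
$$
The maps $F_{z_i}$ have uniformly bounded second derivatives, and $9\lambda/8<2\sigma$. Hence \eqref{block} gives
$$
|\cN(y)_j-\cN(y')_j|\leq CC_1\big(\norm y+\norm{y'}\big)\norm{y-y'}\,e^{-11\lambda|j|/8}.
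$$
So there is $\delta_0=\delta_0(C_1)>0$ such that for $\norm\ell\leq\delta_0$ the equation
$$
y=\ell+\cN(y)
$$
has a unique solution $y=\cY(\ell)$ of norm at most $2\delta_0$, and $\cY$ is Lipschitz with constant $2$. We take $2\delta_0\leq\min(2^{-C_0},\rho/2)$. The solution satisfies
\begin{equation}\label{errors}
y_{j+1}-F_{z_j}(y_j)=\ell_{j+1}-A_{j+1,j}\,\ell_j,
\end{equation}
and it vanishes for $j<j_1$ if $\ell$ does.

For $v\in E^+(z)$ with $C_1|v|\leq\delta_0$, let $\ell^v_j=A_{j,0}v$. Then $\cY(\ell^v)$ is a true backward orbit satisfying \eqref{Phi}, so that
\begin{equation}\label{Philocal}
\Phi_z^+(v)=z+\cY(\ell^v)_0.
\end{equation}
This is the construction of $\Phi_z^+$ near the origin; it extends to all of $E^+(z)$ by equivariance. (Conversely, if $y$ is the backward orbit of a point of $W^+(z)$, then $y-\cN(y)$ is an orbit of the linearized map, and it lies in $E^+$ because of its rate of decay. This gives the inverse of $\Phi^+_z$.) The same discussion applies to $W^-(z)$ with time reversed.

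\subsection{Holes at the macroscopic scale}
Fix $C_1$ so large that \eqref{block}, and also its time-reversed analogue, hold on sets of positive measure. Let $\delta=\min(1,\delta_0/(2C_1))$. For $\theta\in(0,1)$ put
$$
\Omega^\pm(z)=\big\{v\in E^\pm(z):\ |v|\leq\delta,\ \dist(\Phi_z^\pm(v),K)\geq\theta\big\}.
$$

\begin{lemma}\label{lem:good}
Assume \eqref{contra}. For some $\theta$ there are sets $\Lambda_\pm$ of positive measure with the following properties. If $z\in\Lambda_+$, then \eqref{block} holds and $\Omega^+(z)$ contains a ball of radius $\theta$. If $z\in\Lambda_-$, then the time-reversed analogue of \eqref{block} holds, and every one-dimensional subspace of $E^-(z)$ passes through the center of a ball of radius $\theta$ contained in $\Omega^-(z)$.
\end{lemma}

\begin{proof}
The sets $O^\pm(z)=\{v:\Phi_z^\pm(v)\notin K\}$ are open, and they are carried to one another by $dF$ because $K$ is invariant. By \eqref{contra}, for almost every $z$ the set $O^+(z)$ is nonempty and $O^-(z)$ meets every one-dimensional subspace. By compactness of projective space, a bounded part of $O^-(z)$ already meets all of them.

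Now iterate backward in the case of $O^+$, and forward in the case of $O^-$, up to a late visit to the set where the required bound holds with constant $C_1$. At such a visit the same properties hold for $O^\pm\cap\{|v|<\delta\}$. The points with these properties thus form sets visited by almost every orbit, which must have positive measure. By openness and compactness each of these points admits some $\theta>0$, and one value of $\theta$ serves for subsets of positive measure.
\end{proof}

From now on we fix a point $z\in\supp\mu$ that is regular in the sense of Oseledets, whose forward orbit visits $\Lambda_+$ with positive asymptotic frequency, and whose backward orbit visits $\Lambda_-$ with positive asymptotic frequency. We will show that $z\notin K$.

Let $N$ be a large integer. The limit $h\to0$ has already been taken in the definition of the depth, so $N$ is unrelated to $h$. Choose symplectic matrices $Z_j$ that map $\RR^k_x$, $\RR^k_\xi$, $\RR^{2(n-k)}$ onto $E^+(z_j)$, $E^-(z_j)$, $E^0(z_j)$. The angles between Oseledets spaces decay subexponentially along the orbit, so we can arrange that $\norm{Z_j}=e^{o(|j|)}$. By regularity there is $\lambda'\in[0,\lambda)$ such that, uniformly for $|i|,|j|\leq2N$,
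\begin{equation}\label{regular}
\begin{gathered}
\norm{Z_j}=e^{o(N)},\qquad\norm{A_{j,i}|_{E^\pm}}=e^{\pm\lambda(j-i)+o(N)},\\
\norm{A_{j,i}|_{E^0}}\leq e^{\lambda'|j-i|+o(N)}.
\end{gathered}
\end{equation}
Fix $\alpha>0$ with $2\alpha<\lambda-\max(\sigma,\lambda')$ and $8C_0\alpha<\sigma$, and set
$$
r=e^{-\lambda N},\qquad L=e^{\alpha N}.
$$
Let $D(x,\xi;G)$ be defined by \eqref{fastdepth}, with $f=u_z$ and $Z=Z_0$.

\subsection{Holes at the scale $r$}
A hole at time about $\pm N$ corresponds to a hole of size about $r$ at time $0$. Round Gaussians cannot detect a depth much greater than $r^2$ so close to $K$. Squeezed Gaussians do.

\begin{lemma}\label{lem:hard}
Let $m=N+o(N)$ and let $N$ be large. If $z_m\in\Lambda_+$, then
\begin{equation}\label{hardx}
D(x,\xi;L^{-1}I)\geq Lr^2\quad\text{when }A_{m,0}Z_0(x,0,0)\in\Omega^+(z_m),\ |\xi|\leq L^2r.
\end{equation}
If $z_{-m}\in\Lambda_-$, then
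\begin{equation}\label{hardxi}
D(x,\xi;LI)\geq Lr^2\quad\text{when }A_{-m,0}Z_0(0,\xi,0)\in\Omega^-(z_{-m}),\ |x|\leq L^2r.
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{hardx}; the proof of \eqref{hardxi} is the same, with $F^{-1}$ in place of $F$. Let $b=Lr^2$, $v=A_{m,0}Z_0(x,0,0)$ and $w_0=Z_0(x,\xi,0)$. Define frames
$$
S_j=Z_j(L^{-1}I\oplus LI\oplus I)\quad(0\leq j\leq N/2),\qquad S_j=I\quad(j>N/2).
$$
Suppose that $D_z(w_0,S_0)<b$. We apply Proposition~\ref{prop:step} repeatedly, with $L^2$ in place of $L$ for the steps $j\to j+1$ with $j\leq N/2$, and with $2$ in place of $L$ afterwards. Its hypothesis on $|w_j|$ is checked below. We obtain points $w_1,\dots,w_m$ with $D_{z_j}(w_j,S_j)<b$, such that the errors $e_j=w_j-F_{z_{j-1}}(w_{j-1})$ satisfy
$$
|S_j^{-1}e_j|\leq C_0\norm{S_j^{-1}A_{j,j-1}S_{j-1}}\,L^{1/2}r.
$$
Set also $e_0=Z_0(0,\xi,0)\in E^-(z)$.

The matrix $Z_j^{-1}A_{j,j-1}Z_{j-1}$ is block diagonal, so it commutes with $L^{-1}I\oplus LI\oplus I$. Hence $\norm{S_j^{-1}A_{j,j-1}S_{j-1}}=e^{o(N)}$ for $j\leq N/2$. It follows that for $0\leq j\leq N/2$ the $E^+$ component of $e_j$ has length at most $L^{-1/2}re^{o(N)}$, and its other components have length at most $L^2re^{o(N)}$. For $j>N/2$ we simply have $|e_j|\leq L^2r$.

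We now use the map $\cY$ at the point $z_m$, indexing sequences by $j\leq m$, so that the norm is $\sup e^{\sigma(m-j)}|y_j|$. Let $\ell_j=0$ for $j<0$, and
$$
\ell_j=A_{j,m}v+\sum_{0\leq i\leq j}A_{j,i}e_i\qquad(0\leq j\leq m).
$$
By \eqref{block} and \eqref{regular},
\begin{equation}\label{small}
\norm{\ell-\ell^v}\leq e^{o(N)}\Big(e^{-\lambda N/8}+L^{-1/2}+L^2re^{\max(\sigma,\lambda')N}+L^2re^{\lambda N/2}\Big).
\end{equation}
The four terms come, in order, from the indices $j<0$, from the $E^+$ components of the early errors, from their other components, and from the late errors. By the choice of $\alpha$, the right side tends to zero as $N\to\infty$. Since $\norm{\ell^v}\leq\delta_0/2$, we have $\norm\ell\leq\delta_0$, and \eqref{errors} shows that $w_j=\cY(\ell)_j$ for $0\leq j\leq m$. Thus
$$
|w_j|\leq2\delta_0e^{-\sigma(m-j)}.
$$
This is at most $2^{-C_0}$ for all $j$, and at most $L^{-2C_0}$ for $j\leq N/2$. The bound on $w_j$ uses only $e_0,\dots,e_j$, since we may set the later errors equal to zero. It is therefore available at each stage of the induction, and justifies the next application of Proposition~\ref{prop:step}. Clearly also $b\leq L^{-2C_0}$.

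By \eqref{Philocal} and \eqref{small}, the distance from $z_m+w_m$ to $\Phi^+_{z_m}(v)$ tends to zero. Hence $\dist(z_m+w_m,K)\geq\theta/2$. But $D_{z_m}(w_m,I)<b$ and $b\to0$, which contradicts property \eqref{p:uniform}.
\end{proof}

\subsection{End of the proof}
Let $m_0$ be the first time after $N$ with $z_{m_0}\in\Lambda_+$. As the visits have positive asymptotic frequency, $m_0=N+o(N)$. By Lemma~\ref{lem:good} and \eqref{regular}, the set of $x$ allowed in \eqref{hardx} contains a ball with center $x_0$ and radius $2r_0$, where
$$
|x_0|\leq re^{o(N)},\qquad r_0=re^{o(N)}.
$$
We use the notation of \S\ref{sec:model} with this center. Let $\eta,\kappa,M$ be given by Lemma~\ref{lem:growth} for $\vartheta=\theta^2/16$; they do not depend on $N$. Set $G_0=r_0I$.

We first observe that, for large $N$,
\begin{equation}\label{start}
(G_0,a)\text{ is admissible whenever }a=r^2e^{o(N)}.
\end{equation}
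To see this, apply \eqref{change} with $G=a^{-1/2}G_0$ and $G'=L^{-1}I$, at a point with $|x-x_0|\leq r_0$ and $|\xi|\leq a/r_0$. If $|x'-x_0|\geq2r_0$, the second term in \eqref{change} is at least $a/4$. If $|\xi'|\geq L^2r$, the third is at least $L^2r^2/16\geq a$. Otherwise the first is at least $Lr^2\geq a$, by \eqref{hardx}.

We now enlarge this hole using the holes in the past. Fix an integer $m_*\geq1$ with $C_1e^{-7\lambda m_*/8}\leq\kappa/2$. Let $m_1$ be the first time $m\geq N$ with $z_{-m}\in\Lambda_-$, and let $m_{i+1}$ be the first such time that is at least $m_i+m_*$. Again because the visits have positive asymptotic frequency,
\begin{equation}\label{times}
m_i=N+o(N)\quad\text{if }i=o(N).
\end{equation}
Define $Q_i:E^-(z_{-m_i})\to\RR^k_\xi$ by $Z_0(0,Q_iv,0)=A_{0,-m_i}v$. As long as $m_i\leq2N$, all singular values of $Q_i$ are $re^{o(N)}$. Moreover $\norm{Q_i^{-1}Q_{i+1}}\leq\kappa/2$, by the time-reversed form of \eqref{block} at $z_{-m_{i+1}}$.

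We define matrices $G_i$ and numbers $a_i$ for $i\geq1$ recursively. Let $a_i$ be the smallest singular value of $G_{i-1}^tQ_i$. Multiply $G_{i-1}$ on the right by an orthogonal matrix to get a matrix $H_i$ with $|Q_i^tH_i\mathbf e_1|=a_i$, where $\mathbf e_1$ is the first basis vector. Then set
$$
G_i=H_iM.
$$
Since $\norm M\leq2$, we have $a_{i+1}\leq\kappa a_i$. We also put $a_0=a_1/\kappa$.

The ellipsoids $G_iB$ grow geometrically in volume, and we must check that they do not degenerate. We have
$$
G_iG_i^t=H_iM^2H_i^t\leq G_{i-1}G_{i-1}^t+3(H_i\mathbf e_1)(H_i\mathbf e_1)^t,
$$
and
$$
|H_i\mathbf e_1|\leq\norm{Q_i^{-1}}\,a_i\leq\norm{Q_i^{-1}}\norm{Q_i}\,|\det G_{i-1}|^{1/k}.
$$
There are at most $N+1$ indices with $m_i\leq2N$, and $|\det G_i|$ increases with $i$. Summing, we find $\norm{G_i}\leq e^{o(N)}|\det G_i|^{1/k}$ uniformly over these indices. Hence every singular value of $G_i$ equals
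$$
r(\det M)^{i/k}e^{o(N)}.
$$
Since $\det M>1$, and in view of \eqref{times}, there is therefore an index $J=o(N)$ such that
\begin{equation}\label{covered}
0\in x_0+G_JB.
\end{equation}
For $1\leq i\leq J$ we have $m_i=N+o(N)$, the singular values of $H_i$ are $re^{o(N)}$, and $a_i=r^2e^{o(N)}$.

We claim that \eqref{xihole} holds for $(G,a')=(H_i,a_i)$ and all $1\leq i\leq J$. The map $T=a_i^{-1}H_i^tQ_i$ has all its singular values at least $1$, and $|T^t\mathbf e_1|=1$. Let $\nu$ be a unit vector with $|\nu_1|\geq1/R$. Since $\nu_1=\ang{T^{-1}\nu,T^t\mathbf e_1}$, we have $|T^{-1}\nu|\geq1/R$. By Lemma~\ref{lem:good}, $\Omega^-(z_{-m_i})$ contains a ball of radius $\theta$ centered at some point $s_0T^{-1}\nu$, and $|s_0|\leq R$ because $\delta\leq1$. The image of this ball under $T$ contains the ball of radius $\theta$ about $s_0\nu$. In other words,
\begin{equation}\label{inhole}
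a_iH_i^{-t}\xi\in Q_i\,\Omega^-(z_{-m_i})\quad\text{for }|\xi-s_0\nu|<\theta.
\end{equation}
Apply \eqref{change} with $G=a_i^{-1/2}H_i$ and $G'=LI$, at the point $(x_0+H_ix,\,a_iH_i^{-t}\xi)$, where $|x|\leq2$ and $|\xi-s_0\nu|\leq\theta/2$. Note that $\Sigma\leq\Sigma'$ for large $N$. If $\xi'\notin Q_i\Omega^-(z_{-m_i})$, then by \eqref{inhole} the third term in \eqref{change} is at least $a_i\theta^2/16$. If $|x'|\geq L^2r$, the second is at least $L^2r^2/16\geq a_i$. Otherwise the first is at least $Lr^2\geq a_i$, by \eqref{hardxi}. So $d_{H_i,a_i}(x,\xi)\geq\theta^2/16=\vartheta$, which proves the claim.

By \eqref{start}, $(G_0,a_0)$ is admissible. If $(G_{i-1},a_{i-1})$ is admissible then so is $(H_i,a_{i-1})$, and hence, by Lemma~\ref{lem:growth}, so is $(G_i,a_i)$. Thus $(G_J,a_J)$ is admissible. By \eqref{covered}, $D_z(0,S)>0$ in some frame $S$, so $z\notin K$ by property \eqref{p:frame}. This contradicts $\supp\mu\subset K$, and Theorem~\ref{thm:main} is proved.\qed

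\section{Consequences for Spreading of Eigenfunctions}\label{sec:consequences}

We begin with Laplacians. Let $X$ carry a real-analytic Riemannian metric, and let $P=h^2\Delta$ and $E_h=1$. Then $\MS(u)\subset S^*X$ by analytic microlocal ellipticity, and $\MS(u)$ contains the support of every semiclassical measure of $u$. In particular it is nonempty if $\norm u=1$.

Suppose first that $X$ is a surface. An ergodic measure with a positive exponent is then called \emph{hyperbolic}. Its positive exponent is simple, and $W^\pm(z)$ are the strong unstable and stable curves of Pesin. Two hyperbolic measures are \emph{homoclinically related} if the weak unstable manifolds of each meet the weak stable manifolds of the other transversally, for sets of base points of positive measure (see \cite{BCL}).

\begin{corollary}\label{cor:class}
Let $X$ be an analytic surface and let $u$ satisfy \eqref{quasimode}. Then $\MS(u)$ contains the supports of all of the measures in a given homoclinic class, or of none of them.
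\end{corollary}

For example, if $\MS(u)$ contains one hyperbolic closed geodesic that is homoclinically related to a chaotic ergodic component of Liouville measure, then it contains the whole support of that component.

\begin{proof}
Let $\mu$ and $\mu'$ be related, with $\supp\mu\subset\MS(u)$. By Theorem~\ref{thm:main} we may suppose, reversing time if necessary, that $\MS(u)$ contains the weak unstable manifold of $\mu$-almost every point. It then contains a point whose forward orbit is asymptotic to that of a $\mu'$-generic point. Being closed and invariant, it contains $\supp\mu'$.
\end{proof}

A homoclinic class need not be dense a priori. For transitive flows we can nevertheless fill out the entire phase space.

\begin{theorem}\label{thm:transitive}
Let $X$ be a closed orientable analytic surface with topologically transitive geodesic flow, and let $u$ satisfy \eqref{quasimode}. If $\MS(u)\neq S^*X$, then the geodesic flow on $\MS(u)$ has zero topological entropy, and $\MS(u)$ contains no hyperbolic closed geodesic having a transverse homoclinic orbit.
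\end{theorem}

\begin{remark}
The hypothesis holds for the analytic ergodic metrics on the sphere constructed by Burns--Gerber \cite{BG}. It also holds for every analytic metric without conjugate points on an orientable surface of genus at least two \cite{Eberlein}. In the second case, ergodicity of Liouville measure is not required.
\end{remark}

\begin{proof}
We use two results from surface dynamics. The first, due to Alves--Mazzucchelli \cite{AlM}, is that the geodesic flow of every closed orientable surface has a \emph{Birkhoff section}. This is an immersed compact surface in $S^*X$ whose boundary consists of closed orbits, whose interior is embedded and transverse to the flow, and which meets every orbit segment of some fixed length.

The second is Mather's \emph{accumulation lemma} \cite{Mather} (see also \cite{OC}). Let a homeomorphism of a connected surface preserve a finite measure that is positive on open sets. Then any branch of a hyperbolic fixed point that meets a compact connected invariant set is contained in that set.

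Let $K=\MS(u)$, and suppose that $K$ has positive entropy or contains a hyperbolic closed geodesic with a transverse homoclinic orbit. In the first case, the variational principle and Ruelle's inequality give a hyperbolic measure $\mu$ on $K$ of positive entropy. In the second, let $\mu$ be the measure on the closed geodesic. In both cases $\mu$ is homoclinically related to a horseshoe, by the theorem of Katok (\cite{Katok}; for flows see \cite{LY,BCL}) or that of Smale. Choose a closed orbit $\gamma$ of the horseshoe that is not in the boundary of the Birkhoff section. By Theorem~\ref{thm:main} we may suppose, reversing time if necessary, that $K$ contains the weak unstable manifold of $\mu$-almost every point. Some of these cross the stable manifold of $\gamma$ transversally. By the inclination lemma, $K$ contains the unstable manifold of $\gamma$.

Let $\Sigma$ be the interior of the section and $f:\Sigma\to\Sigma$ the return map. It is transitive and preserves a smooth area form of finite total area. Collapse each boundary circle to a point. We obtain a closed surface $\widehat\Sigma$, to which $f$ extends as a homeomorphism. Let $p\in\gamma\cap\Sigma$, and let $f^j$ fix $p$ and its branches. Then $W^u(p)\subset K$, and some branch $\Gamma^s$ of $W^s(p)$ meets $W^u(p)$ transversally at a point $q$. The closure of $W^u(p)$ in $\widehat\Sigma$ is compact, connected and invariant under $f^j$. By the accumulation lemma it contains $\Gamma^s$. Hence $\Gamma^s\subset K$ as well.

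By the inclination lemma, distinct arcs of $W^u(p)$ accumulate in the $C^1$ topology on the unstable arc through $q$, and distinct arcs of $\Gamma^s$ accumulate on the stable arc through $q$. They form a grid. Thus $\Sigma$ contains infinitely many disjoint open discs whose boundaries lie in $K$.

Now suppose that $K\neq S^*X$. Then $\Sigma\setminus K$ is nonempty, open and invariant, hence dense. Each of the discs therefore contains a connected component of $\Sigma\setminus K$, and there are infinitely many components. On the other hand, $f$ permutes the components, and by Poincar\'e recurrence each of them is periodic. The finitely many iterates of one component form a dense set, by transitivity, so there are no other components. This is a contradiction.
\end{proof}

\begin{corollary}
Let $X$ be as in Theorem~\ref{thm:transitive}. Let $h^2\Delta u=u$ and $\norm u=1$, and suppose that the sequence $u$ converges to a semiclassical measure of positive entropy. Then for every nonempty open set $\omega\subset X$,
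$$
\lim_{h\to0}h\log\norm u_{L^2(\omega)}=0.
$$
Moreover, the largest order to which $u$ vanishes at a point of $X$ is $o(1/h)$.
\end{corollary}

\begin{proof}
The microsupport of every subsequence has positive entropy, so it is all of $S^*X$. Hence no subsequence is exponentially small on an open set, which is the first assertion.

The functions $u$ extend holomorphically to a fixed complex neighborhood of $X$, with the bound $Ce^{C/h}$ (see \cite{DF}). Suppose that along a subsequence $u$ vanishes to order at least $c/h$ at points converging to $y$. By the Schwarz lemma, $u$ is then exponentially small on a fixed ball about $y$, which we have just excluded.
\end{proof}

We return to arbitrary dimension. The next result applies in particular when the geodesics that avoid $\omega$ form a hyperbolic set of topological dimension one, whatever its expansion rates and its pressure.

\begin{corollary}
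Let $X$ be a closed analytic Riemannian manifold and $\omega\subset X$ an open set. Let $\Gamma\subset S^*X$ be the union of the orbits that never pass over $\omega$. Assume that every ergodic measure on $\Gamma$ has a positive Lyapunov exponent, and that $\Gamma$ contains no $C^1$ arc that is nowhere tangent to the flow. Then for every $\epsilon>0$ there is $h_0>0$ such that
$$
\norm v\leq e^{\epsilon/h}\Big(\norm v_{L^2(\omega)}+\norm{(h^2\Delta-1)v}\Big),\qquad v\in H^2(X),\quad0<h<h_0.
$$
\end{corollary}

\begin{proof}
Otherwise there is a normalized sequence $u$ that satisfies \eqref{quasimode} and is exponentially small on $\omega$. Its microsupport is a nonempty compact invariant subset of $\Gamma$, and so carries an ergodic measure. By Theorem~\ref{thm:main} it contains a line in some $W^\pm(z)$. Near $z$ this line is nowhere tangent to the flow.
\end{proof}

Finally, let $P$ be any operator as in \S\ref{sec:depth}. By a \emph{whiskered torus} we mean an invariant torus $T\subset T^*X$ on which the flow is conjugate to a minimal linear flow, which has exactly one positive Lyapunov exponent counted with multiplicity, and whose stable and unstable manifolds (the whiskers) are continuously fibered by the curves $W^\mp(z)$, $z\in T$.

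\begin{corollary}\label{cor:arnold}
Let $T_1,\dots,T_m$ be whiskered tori such that the unstable whisker of $T_i$ meets the stable whisker of $T_j$ whenever $|i-j|=1$. If $u$ satisfies \eqref{quasimode} and $\MS(u)$ meets one of the tori, then $\MS(u)$ contains all of them, together with an entire whisker of each.
\end{corollary}

\begin{remark}
The model case is the quantization of Arnold's example \cite{Arnold},
$$
P=\tfrac12(hD_{\theta_1})^2+\tfrac12(hD_{\theta_2})^2+hD_{\theta_3}
+\epsilon(\cos\theta_1-1)\big(1+\epsilon'(\sin\theta_2+\cos\theta_3)\big)
$$
on $\TT^3$. Its eigenfunctions are the Floquet states of a periodically forced system. Each energy surface contains the tori $\{\theta_1=I_1=0,\ I_2=\omega\}$, which are whiskered for irrational $\omega$. Fix $\epsilon>0$ and a compact interval in $(0,\infty)$. Arnold showed that for small $\epsilon'>0$ the whiskers of any two of these tori with nearby frequencies in the interval intersect. So a sequence of Floquet states whose microsupport meets one such torus has all of them in its microsupport, across a range of actions that does not shrink with the perturbation. For $\epsilon'=0$, by contrast, $hD_{\theta_2}$ commutes with $P$, and there are such sequences confined to a single value of $I_2$.
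\end{remark}

\begin{proof}
If $\MS(u)$ meets $T_i$, then it contains $T_i$, by minimality. By Theorem~\ref{thm:main} it contains almost every fiber of one of the two whiskers, and hence the whole whisker, since it is closed. For $|i-j|=1$, either whisker of $T_i$ contains an orbit asymptotic to $T_j$. So $\MS(u)$ meets $T_j$, and we conclude by induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlM} M.~R.~R. Alves and M.~Mazzucchelli, \emph{From curve shortening to flat link stability and Birkhoff sections of geodesic flows}, arXiv:2408.11938.

\bibitem{AFM} N.~Anantharaman, C.~Fermanian-Kammerer, and F.~Maci\`a, \emph{Semiclassical completely integrable systems: long-time dynamics and observability via two-microlocal Wigner measures}, Amer. J. Math. \textbf{137} (2015).

\bibitem{AM} N.~Anantharaman and F.~Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. \textbf{16} (2014).

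\bibitem{Arnold} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964).

\bibitem{ADM} J.~Athreya, S.~Dyatlov, and N.~Miller, \emph{Semiclassical measures for complex hyperbolic quotients}, arXiv:2402.06477.

\bibitem{BP} L.~Barreira and Ya.~Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BFRZ} J.-F. Bony, S.~Fujii\'e, T.~Ramond, and M.~Zerzeri, \emph{Microlocal kernel of pseudodifferential operators at a hyperbolic fixed point}, J. Funct. Anal. \textbf{252} (2007).

\bibitem{BD} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018).

\bibitem{BG} K.~Burns and M.~Gerber, \emph{Real analytic Bernoulli geodesic flows on $S^2$}, Ergodic Theory Dynam. Systems \textbf{9} (1989).

\bibitem{BCL} J.~Buzzi, S.~Crovisier, and Y.~Lima, \emph{Symbolic dynamics for large non-uniformly hyperbolic sets of three dimensional flows}, arXiv:2307.14319.

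\bibitem{Cohen} A.~Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. \textbf{202} (2025).

\bibitem{DF} H.~Donnelly and C.~Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93} (1988).

\bibitem{DJez} S.~Dyatlov and M.~J\'ez\'equel, \emph{Semiclassical measures for higher dimensional quantum cat maps}, arXiv:2108.10463.

\bibitem{DJ} S.~Dyatlov and L.~Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. \textbf{220} (2018).

\bibitem{DJN} S.~Dyatlov, L.~Jin, and S.~Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{Eberlein} P.~Eberlein, \emph{Geodesic flow in certain manifolds without conjugate points}, Trans. Amer. Math. Soc. \textbf{167} (1972).

\bibitem{Folland} G.~B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

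\bibitem{Galkowski} J.~Galkowski, \emph{Quantum ergodicity for a class of mixed systems}, J. Spectr. Theory \textbf{4} (2014).

\bibitem{HJ} G.~A. Hagedorn and A.~Joye, \emph{Semiclassical dynamics with exponentially small error estimates}, Comm. Math. Phys. \textbf{207} (1999).

\bibitem{KS} B.~Kalinin and V.~Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. \textbf{11} (2017).

\bibitem{Katok} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980).

\bibitem{KM} E.~Kim and N.~Miller, \emph{Semiclassical measures on hyperbolic manifolds}, preprint, 2025.

\bibitem{Koosis} P.~Koosis, \emph{The logarithmic integral I}, Cambridge University Press, 1988.

\bibitem{LY} Z.~Lian and L.-S. Young, \emph{Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces}, J. Amer. Math. Soc. \textbf{25} (2012).

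\bibitem{Martinez} A.~Martinez, \emph{An introduction to semiclassical and microlocal analysis}, Springer, 2002.

\bibitem{Mather} J.~N. Mather, \emph{Invariant subsets for area preserving homeomorphisms of surfaces}, Mathematical analysis and applications, Part B, Academic Press, 1981.

\bibitem{NZ} S.~Nonnenmacher and M.~Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. \textbf{203} (2009).

\bibitem{OC} F.~Oliveira and G.~Contreras, \emph{The ideal boundary and the accumulation lemma}, arXiv:2205.14738.

\bibitem{Percival} I.~C. Percival, \emph{Regular and irregular spectra}, J. Phys. B \textbf{6} (1973).

\bibitem{Riviere} G.~Rivi\`ere, \emph{Remarks on quantum ergodicity}, J. Mod. Dyn. \textbf{7} (2013).

\bibitem{Sj} J.~Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque \textbf{95} (1982).

\bibitem{Vacossin} L.~Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, Anal. PDE \textbf{17} (2024).

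\bibitem{VW} A.~Vasy and J.~Wunsch, \emph{Semiclassical second microlocal propagation of regularity and integrable systems}, J. Anal. Math. \textbf{108} (2009); erratum, \textbf{115} (2011).

\bibitem{Wunsch} J.~Wunsch, \emph{Non-concentration of quasimodes for integrable systems}, Comm. Partial Differential Equations \textbf{37} (2012).

\end{thebibliography}

\end{document}
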